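# A fixed variety with arbitrarily small Seshadri constants

Claude

*Autonomous unpublished manuscript*

**Abstract.** Demailly asked in 1992 whether the Seshadri constants of all ample line bundles on a fixed projective manifold have a positive lower bound. We show that they need not, even at a fixed point. Over $\mathbb C$ there is a smooth rational threefold with no such bound, and there are examples in every birational class of dimension at least three. In every positive characteristic there are examples in every birational class of smooth projective varieties of dimension at least two.

## 1. Introduction

We work over an algebraically closed field $k$. Varieties and curves are reduced and irreducible. For an ample line bundle $L$ on a smooth projective variety $X$ and a point $x\in X$, put
$$
\varepsilon(L,x)=\inf_{C\ni x}\frac{L\cdot C}{\operatorname{mult}_xC},\qquad
\varepsilon(X,x)=\inf_{L\text{ ample}}\varepsilon(L,x),\qquad
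\varepsilon(X)=\inf_{x\in X}\varepsilon(X,x).
$$
The first infimum is over curves through $x$. It is positive by Seshadri's criterion.

**Question** (Demailly [De, Question 6.9]). Is $\varepsilon(X)>0$ for every smooth projective variety $X$?

This is also Question 2.2.1 of the survey [B+09]. Question 2.2.7 there asks whether $\varepsilon(X,x)$ can vanish.

### Previous results

The answer is yes for varieties of Picard number one, abelian varieties and toric varieties; see [B+09]. Over $\mathbb C$, Ein, Küchle and Lazarsfeld [EKL] proved that $\varepsilon(L,x)\ge 1/\dim X$ at very general points. For complex surfaces, the Bounded Negativity Conjecture implies $\varepsilon(X,x)>0$ at every point [B+12, §3.6].

In the other direction, Miranda constructed, for each $\eta>0$, a rational surface carrying a Seshadri constant smaller than $\eta$. Viehweg extended this to higher dimensions [La, Examples 5.2.1, 5.2.2]. Bauer [Ba, Proposition 3.3] found such examples on blow-ups of any surface of Picard number one. Hanumanthu and Parameswaran [HP] recently found them on blow-ups of any complex surface. In all these constructions the variety changes with $\eta$.

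Garge and Pramanik [GP] observed that an analogue of $\varepsilon(X)$ vanishes over certain non-closed fields, even for $\mathbb P^2$. This is caused by closed points of unbounded degree and does not apply over an algebraically closed field. To my knowledge, no example with $\varepsilon(X)=0$ was known over any algebraically closed field.

### New results

**Theorem A.** *Let $\operatorname{char}k=0$. There are a smooth projective threefold $X$, with a birational morphism to $\mathbb P^3$, and a point $x\in X$ with the following property. For every integer $e\ge2$ there are an ample line bundle $L_e$ and a curve $C_e$ on $X$ such that*
$$L_e\cdot C_e=1,\qquad \operatorname{mult}_xC_e\ge e .$$
*In particular $\varepsilon(X)=\varepsilon(X,x)=0$.*

**Theorem B.** *Let $\operatorname{char}k=p>0$. There are a smooth projective surface $X$, with a birational morphism to $\mathbb P^2$, and a point $x\in X$ with the following property. For infinitely many powers $q$ of $p$ there are an ample line bundle $L_q$ and a curve $C_q$ on $X$ such that*
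$$L_q\cdot C_q\le 2,\qquad \operatorname{mult}_xC_q=q .$$
*In particular $\varepsilon(X)=\varepsilon(X,x)=0$.*

**Theorem C.** *Let $n\ge3$ if $\operatorname{char}k=0$, and $n\ge2$ if $\operatorname{char}k>0$.*

1. *For every smooth projective variety $Y$ of dimension $n$ there are a smooth projective variety $X$, a birational morphism $X\to Y$, and a point $x\in X$ with $\varepsilon(X,x)=0$.*
2. *There is a smooth projective variety $X$ of dimension $n$ with $K_X$ ample and $\varepsilon(X,x)=0$ for some $x$.*

Since $\varepsilon(X)=1$ for curves, the range of dimensions is optimal in positive characteristic. Over $\mathbb C$, a surface with $\varepsilon(X,x)=0$ would disprove the Bounded Negativity Conjecture. We do not settle the case of complex surfaces.

### Method

The starting point is an idea of Bauer, Pokora and Schmitz [BPS, proof of Theorem 2.3]. To turn a negative curve $C$ into a large Zariski denominator, they control the common divisors of the degrees of line bundles on $C$, and then use a nef class orthogonal to $C$. The same two ingredients show that the least degree of an *ample* line bundle on a contractible curve is the gcd of the degrees of *all* line bundles on it.

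It therefore suffices to find, on one variety, contractible curves with bounded gcd and unbounded multiplicity at one point. In characteristic zero these are fibre products of two $(-1)$-curves that are highly ramified over $\mathbb P^1$ and have coprime degrees. The ramification comes from a non-solvable group of automorphisms with a fixed point. That such groups produce unbounded tangencies is known; see Seigal–Yakovenko [SY] and, on a K3 surface, Hashimoto–Takada [HT].

In characteristic $p$ we pull curves back by a partial Frobenius map, as in the classical examples of unbounded negativity. The passage to a rational surface is inspired by Cheng and van Dobben de Bruyn [CD].

## 2. Ample line bundles of small degree

For a curve $C$ on a projective variety $Z$, let $\delta(C)$ be the positive generator of the subgroup $\{D\cdot C: D\in\operatorname{Pic}Z\}$ of $\mathbb Z$. We write line bundles additively.

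**Lemma 2.1.** *Let $C$ be a curve with $C^2<0$ on a smooth projective surface. Then there is an ample $L$ with $L\cdot C=\delta(C)$.*

*Proof.* Let $A$ be ample, and put $c=-C^2$ and $P=cA+(A\cdot C)C$. Then $P\cdot C=0$. (The class $P/c$ is the positive part used in [BPS].) Choose $D$ with $D\cdot C=\delta(C)$, and then $m>0$ such that $A'=D+mcA$ is ample. Put
$$L=D+mP=A'+m(A\cdot C)C .$$
The first expression gives $L\cdot C=\delta(C)$. The second shows that $L$ is positive on every other curve. A multiple of $L$ is effective and nonzero, so $L^2>0$. By the Nakai–Moishezon criterion, $L$ is ample. ∎

**Lemma 2.2.** *Let $\varphi:Z\to W$ be a morphism of projective varieties that contracts exactly one curve $C$, and suppose $\delta(C)=1$. Let $\pi:X\to Z$ be a birational morphism from a projective variety that is an isomorphism over an open set meeting $C$. Let $\widetilde C$ be the strict transform of $C$. Then there is an ample $L$ on $X$ with $L\cdot\widetilde C=1$.*

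*Proof.* Choose $D\in\operatorname{Pic}Z$ with $D\cdot C=1$, and an ample $A$ on $X$. Put
$$M=A+(1-A\cdot\widetilde C)\,\pi^*D,$$
so that $M\cdot\widetilde C=1$.

Let $V$ be an irreducible component of a fibre of $\psi=\varphi\circ\pi$. Then $\pi(V)$ is a point or $C$. In the first case $M|_V\cong A|_V$. In the second case $V=\widetilde C$. So $M$ is ample on every fibre of $\psi$, and hence is $\psi$-ample [La, Theorem 1.7.8].

For $H$ ample on $W$ and $m\gg0$, the line bundle $L=M+m\psi^*H$ is therefore ample [La, Proposition 1.7.10]. Since $\psi$ contracts $\widetilde C$, we have $L\cdot\widetilde C=1$. ∎

## 3. Proof of Theorem A

In this section $\operatorname{char}k=0$.

### 3.1. A free group fixing a cubic

Let $B\subset\mathbb P^2$ be a smooth cubic. For $p\in B$, let $\sigma_p$ be the birational involution that preserves a general line through $p$ and acts on it as the involution fixing its other two points on $B$. We use the following results of Blanc [Bl].

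* The map $\sigma_p$ has degree 3. If $p$ is not a flex, its base points are $p$, with multiplicity two, and four other points of $B$.
* For finitely many points $p$, the $\sigma_p$ lift to automorphisms of the blow-up of all their base points. These automorphisms fix the strict transform of $B$ pointwise.
* The group generated by the $\sigma_p$ is the free product of the groups $\langle\sigma_p\rangle\cong\mathbb Z/2$.

Take three general points of $B$, with involutions $\sigma_1,\sigma_2,\sigma_3$. Let $S$ be the blow-up of their 15 base points, and let $H\in\operatorname{Pic}S$ be the class of a line. The words of even length in the $\sigma_i$ form a free group $\Phi\subset\operatorname{Aut}S$ of rank two. It fixes pointwise the strict transform of the cubic, which we still call $B$.

Call a line *good* if it meets the cubic in three distinct points, none of which is blown up. We regard good lines as curves on $S$.

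**Lemma 3.1.** *There are a good line $\ell$ and a point $y\in\ell\setminus B$ such that every nontrivial normal subgroup $K\subset\Phi$ contains an element $g$ with $y\notin g(\ell)$.*

*Proof.* If $g\in\Phi$ preserves a good line, then $g^*H=H$. So $g$ comes from a projective transformation that fixes the cubic pointwise, and $g=1$.

If $k$ is uncountable, for instance $k=\mathbb C$, take any good line $\ell$. Choose $y\in\ell\setminus B$ outside the countably many finite sets $\ell\cap g(\ell)$ with $g\ne1$. This proves the lemma in that case.

For arbitrary $k$ we use a theorem of Xie [Xi, Theorem 1.4]: over an algebraically closed field of characteristic zero, a birational self-map of a projective surface with first dynamical degree greater than one has a $k$-point with Zariski dense orbit.

Write $\sigma_i^*H=3H-N_i$, where $N_i$ is supported on the five exceptional curves belonging to $\sigma_i$. The classes $r_i=N_i-2H$ are linearly independent and satisfy
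$$\sigma_i^*r_i=-r_i,\qquad \sigma_i^*r_j=r_j+2r_i\quad(j\neq i).$$
On their span, $\sigma_1\sigma_2\sigma_3$ has trace 17. Hence $(\sigma_1\sigma_2\sigma_3)^2\in\Phi$ has dynamical degree greater than one, and there is a point $y$ with $\Phi y$ dense. Moving $y$ within its orbit, we may assume that it lies neither on $B$ nor on an exceptional curve. A general line $\ell$ through $y$ is good.

Suppose that $y\in g(\ell)$ for all $g\in K$, that is, $Ky\subset\ell$. If $Ky$ is infinite, then $K$ preserves its closure $\ell$, so $K=1$. Otherwise let $r=|Ky|$. By normality, $K(hy)=h(Ky)$ has $r$ elements for every $h\in\Phi$. So for $g\in K$, the automorphism $g^{r!}$ fixes the dense set $\Phi y$ pointwise and is trivial. As $\Phi$ is torsion-free, again $K=1$. ∎

Fix such $\ell$ and $y$, and write $\ell\cap B=\{x_0,x_1,x_2\}$. Let $\mathfrak m$ be the maximal ideal of $\mathcal O=\mathcal O_{S,x_0}$.

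**Lemma 3.2.** *For all $e\ge2$ and $N\ge1$ there is $g\in\Phi$ that acts trivially on $\mathcal O/\mathfrak m^e$ and on $\operatorname{Pic}S/N\operatorname{Pic}S$, and satisfies $y\notin g(\ell)$.*

*Proof.* The group $\Phi$ preserves the conormal line of $B$ in $\mathfrak m/\mathfrak m^2$. It therefore preserves a complete flag in each $\mathfrak m^i/\mathfrak m^{i+1}=\operatorname{Sym}^i(\mathfrak m/\mathfrak m^2)$, and hence in $\mathcal O/\mathfrak m^e$. So its image in $\operatorname{GL}(\mathcal O/\mathfrak m^e)$ is solvable. Its image in $\operatorname{Aut}(\operatorname{Pic}S/N\operatorname{Pic}S)$ is finite.

A free group of rank two has no solvable subgroup of finite index. The common kernel of the two actions is thus a nontrivial normal subgroup, and Lemma 3.1 applies. ∎

### 3.2. Highly ramified $(-1)$-curves

Choose affine coordinates $(t,v)$ on $\mathbb P^2$ such that $x_0$ is the origin and $y$ is the common point at infinity of the lines $t=\text{const}$. Then $\ell=\{t=0\}$.

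Let $S'$ be the blow-up of $S$ at $x_1$, $x_2$ and $y$. The function $t$ defines a morphism $t:S'\to\mathbb P^1$ whose generic fibre is a projective line. Its fibre class is $H-E_y$, where $E_y$ is the exceptional curve over $y$.

**Proposition 3.3.** *For all $e\ge2$ and $N\ge1$ there is a $(-1)$-curve $\Gamma\subset S'$ through $x_0$ such that $t|_\Gamma$ is nonconstant, has degree congruent to $1$ modulo $N$, and vanishes to order at least $e$ at $x_0$.*

*Proof.* Take $g$ as in Lemma 3.2. The curve $g(\ell)\subset S$ is smooth and rational, with self-intersection 1. It passes through $x_0,x_1,x_2$ but not through $y$. So its strict transform $\Gamma$ is a $(-1)$-curve.

The degree of $t|_\Gamma$ is $(H-E_y)\cdot\Gamma=\ell\cdot g(\ell)$. This is positive, because $\ell$ and $g(\ell)$ are distinct and meet. It is congruent to $H^2=1$ modulo $N$.

Finally, $t\circ g^{-1}$ vanishes on $g(\ell)$ near $x_0$, and $t\equiv t\circ g^{-1}\pmod{\mathfrak m^e}$. ∎

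### 3.3. The threefold

Put
$$Z=S'\times_{\mathbb P^1}S',\qquad z=(x_0,x_0).$$
The scheme $Z$ is flat over $\mathbb P^1$ with integral generic fibre, so it is a projective variety of dimension three. The functions $t$ and $v$, together with the copy $v'$ of $v$ on the second factor, identify a neighbourhood of $z$ with an open subset of $\mathbb A^3$. This gives a birational map $Z\dashrightarrow\mathbb P^3$ that is a local isomorphism at $z$.

Let $X$ be a projective resolution of the closure of its graph, chosen to be an isomorphism over the smooth locus (Hironaka). We get birational morphisms $X\to\mathbb P^3$ and $\pi:X\to Z$, and $\pi$ is an isomorphism over a neighbourhood of $z$. Put $x=\pi^{-1}(z)$. The pair $(X,x)$ is now fixed.

Let $e\ge2$. Proposition 3.3 with $N=1$ gives a curve $\Gamma$, of some degree $d$ over $\mathbb P^1$. Applied again with $N=d$, it gives a curve $\Gamma'$ whose degree $d'$ is coprime to $d$. Define
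$$C=\Gamma\times_{\mathbb P^1}\Gamma'=Z\cap(\Gamma\times\Gamma').$$

**(a) $C$ is reduced and irreducible.** It is finite and flat over $\mathbb P^1$. Its generic fibre is the spectrum of $k(\Gamma)\otimes_{k(t)}k(\Gamma')$, which is a field because $\gcd(d,d')=1$.

**(b) $\operatorname{mult}_zC\ge e$.** Let $s,s'$ be local parameters of $\Gamma,\Gamma'$ at $x_0$. On the smooth surface $\Gamma\times\Gamma'$, the curve $C$ has local equation $t|_\Gamma-t|_{\Gamma'}$. This lies in the ideal $(s^e,s'^e)$.

**(c) $\delta(C)=1$.** The projections $C\to\Gamma$ and $C\to\Gamma'$ have degrees $d'$ and $d$. Hence
$$\operatorname{pr}_1^*\mathcal O_{S'}(\Gamma)\cdot C=-d',\qquad \operatorname{pr}_2^*\mathcal O_{S'}(\Gamma')\cdot C=-d,$$
and these numbers are coprime.

**(d) Some morphism from $Z$ to a projective variety contracts $C$ and no other curve.** Let $b:S'\to S_\Gamma$ and $b':S'\to S_{\Gamma'}$ be the blow-downs of $\Gamma$ and $\Gamma'$. Put $\varphi=(b\times b')|_Z$. The positive-dimensional fibres of $b\times b'$ are $\Gamma\times\Gamma'$ and sets of the form $\Gamma\times\{\mathrm{pt}\}$ or $\{\mathrm{pt}\}\times\Gamma'$. The first meets $Z$ in $C$. The others meet $Z$ in finite sets, because $t$ is nonconstant on $\Gamma$ and on $\Gamma'$.

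Let $C_e\subset X$ be the strict transform of $C$. By (b), $\operatorname{mult}_xC_e\ge e$. By (a), (c), (d) and Lemma 2.2, there is an ample $L_e$ on $X$ with $L_e\cdot C_e=1$. This proves Theorem A. ∎

## 4. Proof of Theorem B

The statement is preserved under extension of algebraically closed fields, so we take $k=\overline{\mathbb F}_p$. Every point of an abelian variety over $k$ is then torsion. We identify all tangent spaces of an abelian variety by translation.

### 4.1. The starting data

**Lemma 4.1.** *There exist an abelian surface $A$, an elliptic subgroup $E\subset A$, a finite group $G$ of group automorphisms of $A$ preserving $E$, an endomorphism $\nu$ of $A$ commuting with $G$, and a $G$-invariant curve $C_0\subset A$ with the following properties. Let $j:C\to C_0\subset A$ be the normalization, let $\alpha:A\to A/E$ be the quotient map, and put $a=\alpha\circ j$.*

1. *The curve $C$ has genus at least two, $G$ acts faithfully on $C$, and $a$ is separable of degree two.*
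2. *The Gauss map $\gamma:C\to\mathbb P^1$, which sends a general point to the image of $dj$, is nonconstant.*
3. *We have $\nu^2=0$, and $\alpha\nu j$ is nonconstant.*
4. *The quotient of $C\times E$ by the diagonal action of $G$ is rational.*
5. *We have $C_0^2=8$ if $p$ is odd, and $C_0^2=2$ if $p=2$.*

*Proof for odd $p$.* Let $E_0$ be the elliptic curve $y^2=s^3-s$. Put $A=E_0\times E_0$, with coordinates $(s_1,y_1,s_2,y_2)$. Put $E=0\times E_0$ and $\nu(P,Q)=(Q,0)$. Let $G\cong\mathbb Z/4$ be generated by $(s,y)\mapsto(-s,\sqrt{-1}\,y)$ acting on both factors. Fix $\lambda\ne0,\pm1$, and let $C_0$ be given by $s_2=\lambda s_1$.

This divisor is the preimage of a curve of type $(1,1)$ under the degree four map $A\to\mathbb P^1\times\mathbb P^1$, so $C_0^2=8$. On it, the function $t=y_2/y_1$ satisfies
$$t^2=\frac{\lambda(\lambda^2s_1^2-1)}{s_1^2-1}.$$
The right side has odd order on $E_0$ exactly at the four points with $s_1=\pm1/\lambda$. So $C_0$ is a curve, $a$ is a separable double cover, and $C$ has genus three. The Gauss map is $(ds_2/y_2)/(ds_1/y_1)=\lambda/t$. Properties 1, 2, 3 and 5 follow.

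Let $(s_3,y_3)$ be the coordinates on the second factor of $C\times E$. The functions $t$, $\xi=s_3/s_1$ and $\eta=y_3/y_1$ are $G$-invariant. We have
$$s_1^2=\frac{t^2-\lambda}{t^2-\lambda^3},\qquad y_1^2=s_1^3-s_1 .$$
So $k(C\times E)$ has degree at most four over $k(t,\xi,\eta)$, which is therefore the field of invariants. Substituting into $\eta^2=(\xi^3s_1^2-\xi)/(s_1^2-1)$ gives
$$(\lambda^3-\lambda)\eta^2=(\xi^3-\xi)t^2-\lambda\xi(\xi^2-\lambda^2).$$
This is a smooth conic over $k(\xi)$. By Tsen's theorem it has a rational point, which proves property 4.

*Proof for $p=2$.* Let $C$ be the genus two curve $y^2+y=s^5+s^4$. Let $A$ be its Jacobian, put $j(c)=[c-\infty]$, and let $G=\{\pm1\}$. Then $C_0^2=2$, the element $-1$ induces the hyperelliptic involution, and $\gamma$ is the canonical map. The 2-rank of $A$ is zero by the Deuring–Shafarevich formula.

The map $(s,y)\mapsto(s^2+s,\,y+s^3)$ is a separable double cover from $C$ to the elliptic curve $E_0:y^2+y=s^3$. Let $E$ be the reduced identity component of the kernel of the induced homomorphism $A\to E_0$. The double cover factors through $a:C\to A/E$, and $\deg a\ge2$. So $A/E\cong E_0$ and property 1 holds.

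The curve $E$ is supersingular. Hence $E\cong E_0$, since there is only one supersingular elliptic curve in characteristic two. Choose an elliptic subgroup $E'\subset A$ complementary to $E$ up to isogeny, and an isogeny $A/E'\to E'$. The composite $\nu:A\to A/E'\to E'\subset A$ satisfies $\nu^2=0$ and $\alpha\nu\neq0$. Since $C_0$ contains the origin and generates $A$, property 3 follows.

With coordinates $(s_3,y_3)$ on $E\cong E_0$, the field of invariants on $C\times E$ is generated by $s$, $s_3$ and $\zeta=y+y_3$. It is the function field of the surface
$$\zeta^2+v^3\zeta=s_3^3+s^5v+s^4v^2$$
in $\mathbb P(1,1,2,3)$, with coordinates $(v,s,s_3,\zeta)$. This surface misses the two singular points of the ambient space. The partial derivatives with respect to $\zeta$, $s_3$ and $v$ are $v^3$, $s_3^2$ and $v^2\zeta+s^5$, and they have no common zero on it. So it is a smooth del Pezzo surface of degree one, and is rational. ∎

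### 4.2. Curves with multiplicity $q$ and self-intersection linear in $q$

Fix points $c_1,c_2\in C$ in distinct free $G$-orbits, such that $a$ is étale at $c_i$ and $C_0$ is smooth at $j(c_i)$. Fix $N\ge1$ with $Nj(c_1)=Nj(c_2)=0$.

**Proposition 4.2.** *Let $q$ be a power of $p$ such that $E$ and the action of $G$ on it are defined over $\mathbb F_q$. There is a $G$-invariant curve $T\subset C\times E$ with*
$$T^2=2q\,C_0^2,\qquad T\cdot(C\times0)\equiv C_0^2\pmod q,\qquad \operatorname{mult}_{(c_i,0)}T=q\quad(i=1,2).$$

*Proof.* Let $M$ be a large multiple of $Npq$, and put $u=1+M\nu$. This is an automorphism of $A$ with inverse $1-M\nu$, and $du=\mathrm{id}$. Put
$$a'=\alpha uj=a+M\alpha\nu j.$$
Then $a'$ is separable, because $da'=da$. Its degree is a quadratic polynomial in $M$ with leading coefficient $\deg(\alpha\nu j)>0$. So we may assume $\deg a'>2$.

Define $\mu:C\times E\to A$ by $\mu(c,w)=j(c)+w$. This is the base change of $a$ along $\alpha$. Hence it is finite and flat of degree two, and étale at $(c_i,0)$. Let $F:E\to E$ be the $q$-power Frobenius endomorphism, and define effective divisors
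$$T'=\mu^*(uC_0),\qquad T=(1\times F)^*T'.$$
Both are $G$-invariant.

*Step 1: $T'$ is reduced and irreducible.* Consider the fibre product
$$R=\{(c,c')\in C\times C: a(c)=a'(c')\}.$$
It is a generically étale double cover of the second factor. If it were reducible, there would be a morphism $\beta:C\to C$ with $a\beta=a'$. Such a $\beta$ is separable, hence an isomorphism by the Riemann–Hurwitz formula. This contradicts $\deg a'>2$, so $R$ is a curve.

Now $T'=C\times_{A/E}uC_0$ is finite and flat over $uC_0$. Its generic fibre is that of the second projection of $R$. So $T'$ is a curve, birational to $R$.

*Step 2: $T$ is reduced and irreducible.* On $R$, the projection $T'\to E$ is given by $w=uj(c')-j(c)$. Suppose that $dw$ vanishes identically. Both projections $R\to C$ are separable and $du=\mathrm{id}$, so $\gamma(c)=\gamma(c')$ on $R$. These two maps $R\to\mathbb P^1$ have degrees $\deg a'\cdot\deg\gamma$ and $2\deg\gamma$, a contradiction.

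Thus $T'\to E$ is finite and separable. Since $F$ is purely inseparable, $k(T')\otimes_{k(E),F}k(E)$ is a field. So $T=T'\times_{E,F}E$ is a curve.

*Step 3: intersection numbers.* We have $T^2=2q\,(uC_0)^2=2q\,C_0^2$. The projection formula gives $T\cdot(C\times0)=uC_0\cdot C_0$. By the theorem of the cube, the numerical class of $uC_0=(1-M\nu)^*C_0$ is $C_0+MD+M^2\nu^*C_0$ for an integral class $D$. Hence $uC_0\cdot C_0\equiv C_0^2\pmod q$.

*Step 4: multiplicities.* Let $P=j(c_i)$. The endomorphism $M\nu$ sends $P$ to $0$. It pulls $\mathfrak m_0$ back into $\mathfrak m_P^{pq}$, because multiplication by $p$ factors through the relative Frobenius. So $u^{-1}$ fixes $P$ and acts trivially on $\mathcal O_{A,P}/\mathfrak m_P^{pq}$. If $h$ is a local equation of $C_0$ at $P$, then $uC_0$ has a local equation congruent to $h$ modulo $\mathfrak m_P^{pq}$.

Since $\mu$ is étale at $(c_i,0)$, the function $\mu^*h$ defines a smooth germ there. This germ contains $C\times0$. So $\mu^*h$ is a unit times a local parameter $\tau$ of $E$ at $0$. Therefore $T$ has a local equation of the form
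$$(\text{unit})\cdot F^*\tau+(\text{terms of order at least }pq).$$
As $F^*\tau$ has order $q$, the multiplicity is exactly $q$. ∎

### 4.3. The rational surface

We use the first singular point to make $T$ negative, and keep the second.

Let $V$ be the blow-up of $C\times E$ along the $G$-orbit of $(c_1,0)$. Let $\rho:V\to Z=V/G$ be the quotient map. The surface $Z$ is normal, projective, $\mathbb Q$-factorial and rational. The map $\rho$ is étale at $(c_2,0)$, so $z=\rho(c_2,0)$ is a smooth point.

Let $X\to Z$ be a resolution that is an isomorphism near $z$, and let $x$ be the point over $z$. The surface $X$ has a birational morphism to $\mathbb P^2$ or to a Hirzebruch surface, and these are covered by affine planes. So there is a birational map $X\dashrightarrow\mathbb P^2$ defined at $x$. After further blow-ups away from $x$, we may assume it is a morphism. None of these choices depends on $q$.

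Take $T$ as in Proposition 4.2, and let $\widetilde T\subset V$ be its strict transform. For large $q$,
$$\widetilde T^2=2q\,C_0^2-|G|\,q^2<0 .$$
The curve $\widetilde T$ has intersection number $q$ with each exceptional curve. Its intersection number with the pullback of $C\times0$ is congruent to $C_0^2$ modulo $q$. So $\delta(\widetilde T)$ divides $\gcd(q,C_0^2)$, which is at most 2 by property 5.

Put $\overline T=\rho(\widetilde T)$. The curve $\widetilde T$ is $G$-invariant and contains the free orbit of $(c_2,0)$. Hence
$$\rho^*\overline T=\widetilde T,\qquad \rho_*\widetilde T=|G|\,\overline T,\qquad \overline T^2<0,\qquad \operatorname{mult}_z\overline T=q .$$
For $D\in\operatorname{Pic}V$, the norm $\operatorname{Nm}D\in\operatorname{Pic}Z$ pulls back to $\sum_{g\in G}g^*D$. The projection formula gives $\operatorname{Nm}D\cdot\overline T=D\cdot\widetilde T$. So $\delta(\overline T)\le2$.

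Let $C_q\subset X$ be the strict transform of $\overline T$. Then $\delta(C_q)\le2$ and $\operatorname{mult}_xC_q=q$. Also $C_q^2\le\overline T^2<0$, because the exceptional locus of $X\to Z$ is negative definite. Lemma 2.1 gives an ample $L_q$ with $L_q\cdot C_q\le2$. This proves Theorem B. ∎

## 5. Proof of Theorem C

**Lemma 5.1.** *Let $f:X'\to X$ be a finite surjective morphism of degree $d$ between smooth projective varieties, étale over a neighbourhood of $x$. If $f(x')=x$, then $\varepsilon(X',x')\le d\,\varepsilon(X,x)$.*

*Proof.* Let $L$ be ample on $X$, so that $f^*L$ is ample. Let $C$ be a curve through $x$. The components $C_i$ of $f^{-1}(C)$ satisfy
$$\sum_i f^*L\cdot C_i=d\,L\cdot C,\qquad \sum_i\operatorname{mult}_{x'}C_i=\operatorname{mult}_xC .$$
So some $C_i$ through $x'$ has Seshadri ratio at most $d\,L\cdot C/\operatorname{mult}_xC$. ∎

Let $\pi:X_0\to\mathbb P^r$ and $o\in X_0$ be the birational morphism and the point given by Theorem A (with $r=3$) or Theorem B (with $r=2$). Thus $\varepsilon(X_0,o)=0$.

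Let $Y$ be smooth and projective of dimension $n\ge r$. Choose $r+1$ general sections of a very ample line bundle $H$ on $Y$. Their common zero locus $\Sigma$ is smooth, and it is empty exactly when $n=r$. The blow-up $Y'=\operatorname{Bl}_\Sigma Y$ is a smooth subvariety of $Y\times\mathbb P^r$ that contains $\Sigma\times\mathbb P^r$. The fibres of the projection $f:Y'\to\mathbb P^r$ are linear sections of $Y$. By Bertini's theorem, $f$ is smooth over a dense open set $U$. If $n=r$, then $f$ is finite.

Compose $\pi$ with a general automorphism of $\mathbb P^r$, so that in particular $\pi(o)\in U$. Put
$$X=Y'\times_{\mathbb P^r}X_0\subset Y\times X_0 .$$
We claim that $X$ is smooth of pure dimension $n$, and that its part over the exceptional locus of $\pi$ has smaller dimension.

In characteristic zero, this is Kleiman's transversality theorem [Kl]. In characteristic $p$, the finitely many points of $\mathbb P^2$ over which $\pi$ is not an isomorphism lie in $U$. Over $U$ the map $X\to X_0$ is smooth, and away from those points $X\to Y'$ is an isomorphism. This proves the claim.

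It follows that $X$ is a smooth projective variety and that $X\to Y$ is birational.

If $n=r$, then $X\to X_0$ is finite, and étale over a neighbourhood of $o$. Lemma 5.1 gives $\varepsilon(X,x)=0$ for any $x$ over $o$.

If $n>r$, choose $b\in\Sigma$ and put $x=(b,o)$. Then $X$ contains $\{b\}\times X_0$. For every ample $L$ on $X_0$, the line bundle $(H\boxtimes L)|_X$ is ample and restricts to $L$ on $\{b\}\times X_0$. So $\varepsilon(X,x)\le\varepsilon(X_0,o)=0$. This proves part 1.

For part 2, take a pair $(X,x)$ from part 1 and an integer $d\ge2$ invertible in $k$. Let $A$ be a very ample line bundle with $K_X+(d-1)A$ ample. Let $X'\to X$ be the cyclic cover of degree $d$ branched along a smooth member of $|dA|$ that avoids $x$. Then $X'$ is smooth, and $K_{X'}$ is the pullback of $K_X+(d-1)A$, hence ample. Lemma 5.1 gives $\varepsilon(X',x')=0$ for any $x'$ over $x$. ∎
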